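\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\cc}{\mathfrak c}

\begin{document}

\title[Central zeros of twists by Gr\"ossencharacters]{On the central zeros of Hilbert modular $L$-functions twisted by Gr\"ossencharacters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The twists of a Hilbert newform by the anticyclotomic Gr\"ossencharacters of a CM field of degree $2d$ form a family indexed by a lattice of rank $d$. When the sign is $+1$ and the conductor is bounded, central zeros should be very rare, and for $d=1$ they are known to be finite in number. Under a Heegner hypothesis we prove finiteness, for every $d$, along the powers of any character of nondegenerate infinity type. For a generic CM field we also show that, of the roughly $N^d$ characters with infinity type up to $N$, at most a power of $\log N$ give a vanishing central value. The bound available before was $O(N^{d-1})$. The main tool is an analogue of Wilkie's conjecture, which we prove for every element of $\Z_p[[T_1,\dots,T_d]]$.
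\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When the functional equation of an $L$-function has sign $+1$, a zero at the central point is expected to have an arithmetic cause, such as a rational point or an algebraic cycle. In a family whose weight grows while its ramification stays bounded, these causes ought to run out. Greenberg \cite{Gr83,Gr85} proved that they do for the odd powers of the Gr\"ossencharacter of an elliptic curve over $\Q$ with complex multiplication: only finitely many of the central values with sign $+1$ are zero. It is natural to ask the same question about a Hilbert newform $\pi$ over a totally real field $F$ of degree $d$, and the anticyclotomic Gr\"ossencharacters of a CM extension $K/F$. If $\xi$ is one such character, does $L(1/2,\pi_K\otimes\xi^n)$ vanish for only finitely many $n$? And how many central values vanish when all $d$ components of the infinity type are allowed to vary?

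For $d=1$ the answer comes from $p$-adic $L$-functions. The central values are interpolated by a power series, constructed by Bertolini, Darmon and Prasanna \cite{BDP}, and a non-zero Iwasawa power series in one variable has finitely many zeros. Hsieh \cite{Hs} constructed the power series for every $d$ and, by the method of Hida \cite{Hi}, showed that it is not zero. But it has $d$ variables. Among the roughly $N^d$ infinity types of size at most $N$, its non-vanishing leaves room for about $N^{d-1}$ zeros, and it says nothing about the powers of a given character, since these lie on a line. We know of nothing stronger in the literature for $d>1$. The theorems of Cornut and Vatsal \cite{CV} and of Burungale, He, Tian and Ye \cite{BHTY} concern the other aspect, in which the infinity type is fixed and the conductor grows. Moments are of little help, because the first $N$ powers of $\xi$ have analytic conductors as large as $N^{4d}$.

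We answer the first question for every $d$, provided that the level of $\pi$ splits in $K$ and the infinity type of $\xi$ is nondegenerate. The number of zeros is then finite, and is bounded independently of the infinity type (Theorem \ref{theo:powers}). On the second question we do not reach finiteness, but for a generic CM field we replace $N^{d-1}$ by a power of $\log N$ (Theorem \ref{theo:box}).

Most of the work goes into a statement about arbitrary Iwasawa functions. We show that for any $f\in\Z_p[[T_1,\dots,T_d]]$ the solutions of
\[
f\big((1+p)^{k_1}-1,\dots,(1+p)^{k_d}-1\big)=0
\]
in integers $|k_j|\le N$ lie on $O((\log N)^\kappa)$ affine subspaces, on each of which the left side vanishes identically (Theorem \ref{theo:count}). This should be compared with the theorem of Pila and Wilkie \cite{PW}, whose $p$-adic versions are due to Cluckers, Comte and Loeser \cite{CCL} and to Binyamini and Kato \cite{BK}. These give $O(N^\epsilon)$ points outside the algebraic part of the zero set. Wilkie conjectured a power of $\log N$ for sets defined with the real exponential function. This was proved by Binyamini, Novikov and Zak \cite{BNZ}, and there is an analogue over $\C((t))$ \cite{BCN}. In those works the functions satisfy algebraic differential equations. Our $f$ need satisfy none, and we use instead the wild ramification of the $p$-adic logarithm. From it we obtain a B\'ezout estimate, together with a result of Ax--Lindemann type (compare \cite{Ax}) which shows that the algebraic part is linear.

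It then remains to deal with the linear subspaces. As in Greenberg's work, a $p$-adic $L$-function converts vanishing along a line of infinity types into vanishing for twists of finite order. There is one such function for each isomorphism $\C\cong\C_p$, and the twists obtained depend on the isomorphism. Using the different isomorphisms in turn, we collect all the twists, and this contradicts Hsieh's theorem.

\subsection{Background to the family}\label{sec:background}

Let $K$ be a totally imaginary quadratic extension of a totally real field $F$ of degree $d$. Put
\[
\XX=\{m=(m_\sigma)_{\sigma:K\to\C}\;:\;m_\sigma\in\Z,\ m_{\bar\sigma}=-m_\sigma\},\qquad \alpha^m=\prod_\sigma\sigma(\alpha)^{m_\sigma}.
\]
The lattice $\XX$ has rank $d$. An automorphism $\tau$ of $\C$ acts on it by $(\tau m)_{\tau\sigma}=m_\sigma$, so that $\tau(\alpha^m)=\alpha^{\tau m}$ for $\alpha\in K^\times$. The action factors through the Galois group of the normal closure of $K$. We call $m$ \emph{nondegenerate} if its conjugates $\tau m$ span $\XX\otimes\Q$. For the vector which is $1$ on a CM type, this is the usual nondegeneracy of the type \cite{Ku}.

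Let $r(K)$ be the largest dimension of a proper subspace of $\XX\otimes\Q$ which is stable under every $\tau$. Thus $r(K)=0$ exactly when every non-zero $m$ is nondegenerate. This is the case for a generic CM field, meaning one whose normal closure has the largest possible degree $2^dd!$. It is also the case for every quartic CM field that is not biquadratic.

A Hecke character $\chi$ of $K$ is \emph{anticyclotomic} if it is trivial on the ideles of $F$. It is then unitary, and its archimedean component is $a\mapsto a^m$ for some $m\in\XX$, its \emph{infinity type}.

Throughout, $\pi$ is the automorphic representation of a Hilbert newform over $F$ without complex multiplication, with trivial central character and even weights $k_\sigma\ge2$. We assume the Heegner hypothesis: \emph{every prime dividing the level of $\pi$ splits in $K$}. We write $\pi_K$ for the base change to $K$, and normalise $L(s,\pi_K\otimes\chi)$ to have its centre at $s=1/2$. We call an anticyclotomic $\chi$ \emph{admissible} if
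\begin{equation}\label{eq:adm}
|m_\sigma|\ge k_\sigma/2\qquad\text{for all }\sigma .
\end{equation}
The sign of the functional equation is then $+1$. Given an ideal $\cc$ of $K$, the number of admissible characters with conductor dividing $\cc$ and with all $|m_\sigma|\le N$ is of order $N^d$.

\section{Zeros of Iwasawa functions on algebraic curves}\label{sec:curves}

Let $p$ be an odd prime, let $|p|=1/p$, and let $\OO$ be the ring of integers of $\C_p$. We write $\log_p$ for the $p$-adic logarithm and $\lg$ for the real logarithm to the base $p$. Let $\G$ be the disc $|z-1|<1$. It is a $\Z_p$-module under multiplication, so a linear map $q:\Z_p^d\to\Z_p^{d'}$ induces a map $q:\G^d\to\G^{d'}$.

We regard the elements of $\Lambda_d=\Z_p[[T_1,\dots,T_d]]$ as functions of $z=1+T\in\G^d$. If $I\subset\Lambda_d$ is an ideal with generators $f_i$, and $z$ has coordinates in a complete valued extension of $\C_p$, we put
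\[
|I(z)|=\max_i|f_i(z)| .
\]
This does not depend on the generators. For a subspace $W\subset\Q_p^d$, let $S_W$ be the group generated by the points $\omega^v=(\omega^{v_1},\dots,\omega^{v_d})$ with $\omega\in\G(\C_p)$ and $v\in W\cap\Z_p^d$. Expanding in a basis of $W\cap\Z_p^d$, we see that
\begin{equation}\label{eq:SW}
\exp(pX)\in S_W\qquad\text{for all }X\in(W\otimes\C_p)\cap\OO^d .
\end{equation}

\begin{theorem}\label{theo:bezout}
For every ideal $I\subset\Lambda_d$ there is a constant $\kappa$ with the following property. Let $z_0\in\G^d(\C_p)$, let $A$ be a $d\times s$ matrix over $\Z_p$, and put
\[
Z=\{X\in\OO^s:\ |I(z_0\exp(pAX))|=0\}.
\]
Suppose that an irreducible algebraic curve $C\subset\C_p^s$ of degree $D$ contains more than $(2D)^\kappa$ points of $Z$. Let $X_0$ be one of them, and let $W$ be the smallest subspace of $\Q_p^d$ such that $A(C-X_0)\subset W\otimes\C_p$. Then $I$ vanishes on $z_0\exp(pAX_0)S_W$. In particular, $Z$ contains every point of $\OO^s$ in the affine span of $C$.
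\end{theorem}

The proof takes up the rest of this section. Implied constants depend only on $I$ (and hence on $p$ and $d$).

\subsection{Removing a variable}

The first lemma is a quantitative relative of the results of Monsky \cite{Mo} and Serban \cite{Se} on torsion zeros, and the use of compactness in its proof goes back to Monsky.

\begin{lemma}\label{lem:monsky}
Let $d\ge1$ and let $I\subset\Lambda_d$ be an ideal. There are positive integers $\ell$ and $c$, and finitely many pairs consisting of a linear map $q_a:\Z_p^d\to\Z_p^{d-1}$ and an ideal $I_a\subset\Lambda_{d-1}$, such that
\begin{align}
|I(z)|&\le\min_a|I_a(q_az)|,\label{eq:upper}\\
\max_{j\in\Z}|I(\zeta^jz)|&\ge p^{-c}\min_a|I_a(q_az)| .\label{eq:lower}
\end{align}
Here $z$ is any point of $\G^d$ over a complete extension of $\C_p$, and $\zeta\in\G^d$ is any torsion point of order at least $p^\ell$.
\end{lemma}

\begin{proof}
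Let $v\in\Z_p^d$ be primitive. Change coordinates by an element of $\mathrm{GL}_d(\Z_p)$ so that $v=(1,0,\dots,0)$, and let $q_vz=z'=(z_2,\dots,z_d)$. Expand the generators of $I$ as $f_i=\sum_kf_{ik}(z')T_1^k$, and let $I_v$ be the ideal generated by all the $f_{ik}$. Clearly $|I(z)|\le|I_v(z')|$. As $\Lambda_{d-1}$ is Noetherian, $I_v$ is generated by the $f_{ik}$ with $k<c_v$, for some $c_v\ge1$. Choose $\ell_v\ge1$ with $p^{\ell_v}\ge c_v$. We claim that
\begin{equation}\label{eq:onev}
\max_{\omega^{p^{\ell_v}}=1}|I(\omega^vz)|\ge p^{-c_v}|I_v(z')| .
\end{equation}
We may assume that the right side is not zero. Take $i$ and $k<c_v$ with $|f_{ik}(z')|=|I_v(z')|$. The series $f_i(1+T_1,z')/f_{ik}(z')$ has integral coefficients, and the coefficient of $T_1^k$ is $1$. By Weierstrass preparation it is a unit times a monic polynomial of degree less than $c_v$. The $p^{\ell_v}$ points $\omega z_1-1$ are at distance at least $1/p$ from one another. Each root is therefore at distance less than $1/p$ from at most one of them, and so one of them is at distance at least $1/p$ from every root. This gives (\ref{eq:onev}).

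The sets $v+p^{\ell_v}\Z_p^d$ cover the compact set of primitive vectors. Take a finite subcover, with centres $v_a$. Let $q_a$ and $I_a$ be the corresponding maps and ideals, and let $\ell$ and $c$ be the largest of the $\ell_{v_a}$ and of the $c_{v_a}$. A torsion point $\zeta$ of order at least $p^\ell$ has the form $\omega_0^w$, where $w$ is primitive and $\omega_0$ is a root of unity of the same order. We have $w\equiv v_a\bmod p^{\ell_{v_a}}$ for some $a$. The powers of $\zeta$ then include all the points $\omega^{v_a}$ that occur in (\ref{eq:onev}), and (\ref{eq:lower}) follows.
\end{proof}

\subsection{The logarithmic cover of a curve}

We use Berkovich's analytic curves \cite{Be}. Let $C$ be a connected smooth projective curve of genus $g$ over $\C_p$. By a \emph{segment} of $C^{\rm an}$ we mean a closed arc consisting of points of types 2 and 3, parametrised by length. On the skeleton of an annulus with coordinate $\theta$, the parameter is $\lg|\theta|$.

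The facts we need are the stable reduction theorem and the Slope Formula, in the form given in \cite{BPR}. Given $e\ge1$ points of $C(\C_p)$, there is a skeleton of $C^{\rm an}$ with $O(g+e)$ edges, among which is an infinite ray running to each of the points. The curve retracts onto the skeleton, and the preimage of an open subinterval of an edge, with endpoints of type 2, is an open annulus. A skeleton can be enlarged to contain any finite set of segments. If the divisor of a rational function $\varphi$ is supported on the given points, then $\lg|\varphi|$ factors through the retraction and is affine with integer slope on each edge, and its outgoing slopes at each vertex add up to zero. These slopes are at most $\deg\varphi$ in absolute value, because a function of slope $k\neq0$ on an annulus takes some value $|k|$ times there.

Let $x=(x_1,\dots,x_d)$ be rational functions on $C$. We say that $(C,x)$ has \emph{complexity at most $D$}, where $D\ge1$, if $g\le D$ and a single effective divisor of degree at most $D$ bounds the poles of all the $x_j$. The same is then true of each $(C,q_ax)$. Put $h=\max_j\lg|x_j|$, and for $n\ge1$ define
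\begin{align*}
C_n&=\{\eta\in C^{\rm an}:h(\eta)\le n-1\},\\
Y_n&=\{(\eta,z):\eta\in C_n,\ z_j^{p^n}=\exp(p^nx_j)\text{ for all }j\}.
\end{align*}
If $x$ is not constant then $C_n$ is an affinoid, and the rational functions without poles on $C_n$ are dense in its ring of functions. The map $Y_n\to C_n$ is a finite \'etale torsor under $\mu_{p^n}^d$, which acts by multiplying $z$. On $Y_n$ we have $z\in\G^d$ and $\log_pz=x$. Also $Y_n\subset Y_{n+1}$, and $z\mapsto q_az$ maps $Y_n$ to the corresponding cover for $(C,q_ax)$.

Fix $z_0\in\G^d(\C_p)$, and consider the continuous functions from $Y_n$ to $[-\infty,0]$ given by
\[
u=\lg|I(z_0z)|,\qquad u_a=\lg|I_a(q_a(z_0z))|,\qquad \tilde u=\min_au_a .
\]
The next lemma shows that far enough out on the curve the cover is so ramified that $u$ can be replaced by $\tilde u$.

\begin{lemma}\label{lem:wild}
Let $(C,x)$ have complexity at most $D$, with $x$ not constant. Let $n\ge1$ and $n'=n+\ell+\lceil\lg D\rceil+1$. There is an open interval $J\subset(n'-2,n'-1)$ with rational endpoints such that $h^{-1}(J)$ is a disjoint union of $O(D)$ open annuli. The skeleton of each annulus has length $\gg D^{-2}$, and $h$ maps it affinely onto $J$. If $y\in Y_{n'}$ lies above a point $\eta$ of type $3$ on one of these skeleta, then
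\begin{equation}\label{eq:compare}
\tilde u(y)-c\le u(y)\le\tilde u(y).
\end{equation}
\end{lemma}

\begin{proof}
Take a skeleton of $C^{\rm an}$ adapted to the zeros and poles of the non-zero $x_j$, and subdivide it so that on each edge $h$ agrees with a single $\lg|x_j|$. It has $O(D)$ edges and vertices. We can therefore choose $J$, of length $\gg1/D$, to avoid the values of $h$ at the vertices. On an edge which meets $h^{-1}(J)$, the slope of $h$ is non-zero and at most $D$ in absolute value. This proves the assertions about the annuli.

Suppose that the stabiliser $H$ of $y$ contains an element $\zeta$ of order at least $p^\ell$. Then $|I(\zeta^jz_0z)|$ has the same value at $y$ for every $j$, and (\ref{eq:compare}) follows from Lemma \ref{lem:monsky}, applied over the completed residue field $\mathcal H(y)$. So it is enough to show that $H$ is not killed by $p^\ell$.

Suppose that it is, and let $j$ be the index with $h=\lg|x_j|$ on our annulus. The extension $\mathcal H(y)/\mathcal H(\eta)$ is Galois with group $H$, so $w=z_j^{p^\ell}$ lies in $\mathcal H(\eta)$. Let $\theta$ be a coordinate on the annulus, and let $\rho=|\theta(\eta)|\notin p^\Q$. Then $\mathcal H(\eta)$ consists of the Laurent series $\sum a_i\theta^i$ with $|a_i|\rho^i\to0$ as $|i|\to\infty$, and its absolute value is $\max|a_i|\rho^i$. For a non-zero element $\varphi$, define the integer $\operatorname{ord}\varphi$ by $|\varphi|\in p^\Q\rho^{\operatorname{ord}\varphi}$. If $\varphi$ is a rational function on $C$, this is the slope of $\lg|\varphi|$ at $\eta$. In particular $\operatorname{ord}x_j\ne0$.

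Write $w=a_0(1+T)$, where $a_0\in\G(\C_p)$ is the constant term of $w$. Then $|T|<1$, and
\[
\varphi:=p^\ell x_j-\log_pa_0=\log_p(1+T).
\]
Since $x_j$ is not constant, $T\ne0$. As $T$ has no constant term, $\operatorname{ord}T\ne0$. The terms $T^i/i$ therefore have distinct absolute values, and for the largest of them
\[
|\varphi|=|T^i/i|<i,\qquad \operatorname{ord}\varphi=i\operatorname{ord}T .
\]
But $\varphi$ is a rational function of degree at most $D$. Hence $i\le D$ and $|\varphi|<D$. Because $\operatorname{ord}x_j\ne0$, we have $|p^\ell x_j|\ne|\log_pa_0|$, and so $|p^\ell x_j|\le|\varphi|<D$. This says that $h(\eta)<\ell+\lg D\le n'-2$, which is a contradiction.
\end{proof}

\subsection{Isolated zeros}

For $y\in Y_n$ above $\eta$, arrange the $p^{nd}$ numbers $u(\zeta y)$, $\zeta\in\mu_{p^n}^d$, in decreasing order as $u^{(1)}(\eta)\ge u^{(2)}(\eta)\ge\cdots$. We call the $u^{(k)}$ the \emph{branches} of $u$ at level $n$. They are continuous on $C_n$, since $Y_n\to C_n$ is a quotient map. The branches of $\tilde u$ are defined in the same way.

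We say that a continuous function from $C_n$ to $[-\infty,0]$ is \emph{$L$-regular} if on every segment it is either identically $-\infty$, or finite and $L$-Lipschitz. We shall use the following remark.
\begin{quote}
($*$) A continuous function which at every point agrees with one of finitely many $L$-regular functions is $L$-regular.
\end{quote}
Indeed, on a segment its finite values are bounded, so by continuity it is finite everywhere or nowhere. If it is finite, then near any point it can agree only with those of the given functions which have the same value at that point. Its difference quotients at every point are thus locally bounded by $L$, and it is $L$-Lipschitz.

\begin{lemma}\label{lem:slopes}
For every ideal $I\subset\Lambda_d$ there is a constant $\kappa$ such that, for all $(C,x)$ of complexity at most $D$, all $z_0$ and all $n\ge1$,
\begin{enumerate}
\item[(a)] the branches of $u$ at level $n$ are $(Dp^n)^\kappa$-regular;
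\item[(b)] there are at most $(Dp^n)^\kappa$ points of $C_n(\C_p)$ above which $I(z_0z)$ has an isolated zero on $Y_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ is constant, and in particular if $d=0$, then $z$ is locally constant and there is nothing to prove. We therefore assume that $x$ is not constant, and argue by induction on $d$. Take $n'$ and $J$ from Lemma \ref{lem:wild}. We work on $Y_{n'}$, which has $Q=p^{n'd}$ sheets. Note that $p^{n'}\ll Dp^n$.

At every point, each branch of $\tilde u$ agrees with one of the branches attached to some triple $(I_a,q_ax,q_az_0)$. By the inductive hypothesis and ($*$), the branches of $\tilde u$ are $L$-regular on $C_{n'}$, with $L=(Dp^n)^{O(1)}$. For $t\in\Q$ put
\[
\Phi_t=\sum_{k=1}^Q\max(u^{(k)},t),\qquad \widetilde\Phi_t=\sum_{k=1}^Q\max(\tilde u^{(k)},t).
\]
Then $\widetilde\Phi_t$ is $QL$-Lipschitz on segments. By (\ref{eq:compare}) and continuity,
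\begin{equation}\label{eq:close}
\widetilde\Phi_t-Qc\le\Phi_t\le\widetilde\Phi_t
\end{equation}
on the skeleta of the annuli of Lemma \ref{lem:wild}.

Choose $\beta\in\C_p$ with $\lg|\beta|=t$, and let $g_0=\beta^Q,g_1,g_2,\dots$ be the coefficients of the polynomial
\[
\prod_{\zeta}\Big(\beta U_0+\sum_{i\geq 1} f_i(z_0\zeta z)U_i\Big)
\]
in the indeterminates $U_i$, where $\zeta$ runs over $\mu_{p^{n'}}^d$. They are invariant under this group, and so are analytic functions on $C_{n'}$. By Gauss's lemma,
\begin{equation}\label{eq:max}
\Phi_t=\max_i\lg|g_i| .
\end{equation}
The right side is unchanged if we alter $g_1,g_2,\dots$ by less than $|g_0|$, so we may take them to be rational functions. It follows from (\ref{eq:max}) that $\Phi_t$ is convex on the skeleton of each annulus. It also follows that its outgoing slopes at any point of type 2 with $h<n'-1$ have a non-negative sum, since they dominate the slopes of any $\lg|g_i|$ which attains the maximum there.

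Let $h_0$ be the midpoint of $J$, and let $P=\{h\le h_0\}$, so that $C_n\subset P\subset C_{n'}$. There are $O(D)$ directions leading out of $P$, one at the midpoint of the skeleton of each annulus. By convexity and (\ref{eq:close}), the slope of $\Phi_t$ in each of these directions is at most $QL+O(QD^2)$. Hence the positive slopes among them add up to at most
\[
L'=(Dp^n)^{O(1)},
\]
uniformly in $t$.

Now take a skeleton of $C^{\rm an}$ adapted to the $x_j$ and the $g_i$, and containing any segments that we wish to study. Subdivide it so that the boundary points of $P$ are vertices and $\Phi_t$ is affine on each edge in $P$. On the rays in $P$ it is constant, being bounded. Let $\mathcal V$ be a set of vertices in $P$, and add up the outgoing slopes of $\Phi_t$ at all of them. The edges in $P$ with both ends in $\mathcal V$ contribute nothing. We obtain
\begin{equation}\label{eq:flux}
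\sum_{E}\big(\text{slope of $\Phi_t$ along $E$}\big)\ge-L',
\end{equation}
where $E$ runs over the edges in $P$ that lead from $\mathcal V$ to its complement.

Apply this to the set of vertices at which $\Phi_t$ exceeds a given number. All the terms in (\ref{eq:flux}) are then negative, and every edge of non-zero slope occurs for some choice of the number. So $\Phi_t$ is $L'$-Lipschitz on every segment of $P$. Now
\[
u^{(1)}+\dots+u^{(k)}=\inf_{t\in\Q}\big(\Phi_t-(Q-k)t\big).
\]
These partial sums are therefore $L'$-regular on $C_n$, and so the $u^{(k)}$ are $2L'$-regular there. At every point the branches at level $n$ are among the branches at level $n'$, so (a) follows from ($*$).

For (b), let $\eta_1,\dots,\eta_M$ be distinct points of the kind in question. Choose a local coordinate $\theta_i$ at $\eta_i$, and disjoint discs $|\theta_i|\le\epsilon_i$ in $P$ with $\epsilon_i\in p^\Z$. If these are small enough then $Y_{n'}$ splits over them, and on each sheet $u$ is either identically $-\infty$ or a constant plus $e\lg|\theta_i|$, with an integer $e\ge0$. On at least one sheet $e\ge1$. So if $t$ is sufficiently negative, $\Phi_t$ has slope at most $-1$ in the direction entering each open disc $|\theta_i|<\epsilon_i$. Include these directions in the skeleton, and let $\mathcal V$ consist of the vertices of $P$ outside the open discs. Then (\ref{eq:flux}) gives $M\le L'$.
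\end{proof}

\subsection{Identical vanishing}

\begin{lemma}\label{lem:ax}
Let $I\subset\Lambda_d$ be an ideal and let $z_0\in\G^d(\C_p)$. Suppose that $x$ vanishes at $\eta\in C(\C_p)$, and that $I(z_0\exp x)$ vanishes in a neighbourhood of $\eta$. Let $W$ be the smallest subspace of $\Q_p^d$ such that $x$ takes its values in $W\otimes\C_p$. Then $I$ vanishes on $z_0S_W$.
\end{lemma}

\begin{proof}
If $x$ is constant then $W=0$ and the assertion is clear. Otherwise we use induction on $d$, and apply Lemma \ref{lem:wild} with $n=1$. Let $Y'$ be the connected component of $Y_{n'}$ which contains $(\eta,1)$. It is a smooth connected affinoid curve, so a non-zero function on it vanishes only at finitely many points, all defined over $\C_p$. Thus $u=-\infty$ on $Y'$.

The image of $Y'$ is the connected component $C'$ of $C_{n'}$ through $\eta$. The function $h$ takes the value $n'-1$ on $C'$. For otherwise $C'$ would be open and closed in the connected space $C^{\rm an}$, although it omits the poles of $x$. Since $h(\eta)=-\infty$, the component $C'$ meets $h^{-1}(J)$, and so it contains one of the annuli. Hence there is a point $y\in Y'$, above a point of type 3, at which (\ref{eq:compare}) holds.

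It follows that $u_a(y)=-\infty$ for some $a$, and so $u_a=-\infty$ on all of $Y'$. In particular $I_a(q_a(z_0)\exp(q_ax))$ vanishes near $\eta$. The subspace attached to $q_ax$ is $q_aW$, so by induction $I_a$ vanishes on $q_a(z_0)S_{q_aW}$. This set contains $q_a(z_0S_W)$, and the lemma follows from (\ref{eq:upper}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:bezout}]
The smooth projective model of $C$, with the functions $x=pAX$, has complexity at most $D^2$. Each point of $C\cap Z$ comes from a point $\eta$ of the model, and $(\eta,\exp x(\eta))\in Y_1$ is a zero of $I(z_0z)$. If $\kappa$ is large enough then, by Lemma \ref{lem:slopes}(b), one of these zeros is not isolated. Apply Lemma \ref{lem:ax} there, with $x-x(\eta)$ in place of $x$ and $z_0\exp x(\eta)$ in place of $z_0$. We find that $I$ vanishes on $z_0\exp(x(\eta))S_W$. By (\ref{eq:SW}), this coset contains $z_0\exp(pAX)$ for every $X\in\OO^s$ in the affine span of $C$, including $X_0$.
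\end{proof}

\section{Integer zeros of Iwasawa functions}

We can now prove the analogue of Wilkie's conjecture.

\begin{theorem}\label{theo:count}
Let $I\subset\Lambda_d$ be an ideal, let $\gamma:\Z^s\to(1+p\Z_p)^d$ be a homomorphism, and let $\mathcal Z$ be the set of $k\in\Z^s$ such that $I$ vanishes at $\gamma(k)$. There is a constant $\kappa$ such that, for $N\ge3$, the set $\mathcal Z\cap[-N,N]^s$ is covered by $O((\log N)^\kappa)$ affine subspaces $E\subset\Q^s$ with $E\cap\Z^s\subset\mathcal Z$.
\end{theorem}

We use the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form introduced by Heath-Brown \cite{HB}. The idea of running it with Weierstrass division, and of descending in dimension by means of a B\'ezout estimate, is due to Binyamini and Novikov \cite{BN}; see also \cite{BK}. For the facts about Tate algebras see \cite[Chapter 5]{BGR}.

\begin{proof}
We treat the residue classes of $k$ modulo $p$ separately, replacing $I$ by a translate and $\gamma$ by $\gamma^p$. This is harmless. Indeed, on $E\cap\Z^s$ the functions $f(\gamma(k))$ are convergent power series in the lattice coordinates, so they vanish identically if they vanish on a coset of finite index. We may thus assume that $\gamma(k)=\exp(pAX)$, where $X=pk$ and $A$ is a matrix over $\Z_p$.

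Let $\mathcal S$ be the set of points $X=pk$ with $k\in\mathcal Z\cap[-N,N]^s$. Fix a finite set of generators of $I$, and for each generator $f$ let $Z_f$ be the zero set in $\OO^s$ of $f(\exp(pAX))$.

\begin{lemma}\label{lem:step}
Let $V\subset\C_p^s$ be an irreducible variety of dimension $e\ge1$ and degree $\delta$ which meets $\mathcal S$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Every point of $\OO^s$ in the affine span of $V$ lies in all the $Z_f$.
\item[(ii)] Some polynomial of degree $\ll\delta^{O(1)}(\log N)^{e-1}$ vanishes on $\mathcal S\cap V$ but not on $V$.
\end{enumerate}
\end{lemma}

The theorem follows from the lemma by starting with $V=\C_p^s$. In case (i) we keep the affine subspace of $\Q^s$ spanned by the $k$ with $pk\in\mathcal S\cap V$. In case (ii) we cut $V$ by the polynomial, and replace it by those components of the intersection which meet $\mathcal S$. These have dimension $e-1$, and their degrees add up to at most $\delta$ times the degree of the polynomial. A component of dimension zero is itself a subspace of the required kind. The process stops after at most $s$ steps, and at each step the number of varieties and their degrees are bounded by a constant times a power of $\log N$.

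To prove the lemma, suppose that (i) fails for the generator $f$. Let $V_1$ be the affinoid cut out of $V$ by the unit polydisc. It has pure dimension $e$. We claim that none of its irreducible components is contained in $Z_f$. If one were, then $Z_f$ would contain a neighbourhood in $V$ of some point $X_0$. Any finite subset of $V$ lies on an irreducible curve in $V$ (blow up the points and use Bertini's theorem). So there is such a curve through $X_0$ with the same affine span as $V$. It has infinitely many points in $Z_f$, and then Theorem \ref{theo:bezout} contradicts the choice of $f$.

Next we choose coordinates. If $e<s$, then $V$ lies on a hypersurface of degree at most $\delta$. We scale its equation to have coefficients in $\OO$ and non-zero reduction. After a change of variables in $\mathrm{GL}_s(\OO)$, the reduction is monic in the last variable, up to a constant. By Weierstrass preparation the equation is then a unit times a monic polynomial in that variable. The closure of the projection of $V$ to the other variables again has degree at most $\delta$, so we may repeat the process in those variables. We arrive at linear coordinates $Y_1,\dots,Y_s$ on $\OO^s$, and at polynomials
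\[
\omega_j\in\OO\langle Y_1,\dots,Y_{j-1}\rangle[Y_j]\qquad(e<j\le s),
\]
monic of degree at most $\delta$, which vanish on $V_1$.

In particular, the projection of $V_1$ to the unit polydisc in $Y_1,\dots,Y_e$ is finite. By the claim above, $V_1\cap Z_f$ has pure dimension $e-1$, and so does its image. Tate algebras have unique factorisation, so the image is the zero set of a single squarefree series. After a linear change of $Y_1,\dots,Y_e$ we may take this series to be a monic polynomial
\[
\omega_e\in\OO\langle Y'\rangle[Y_e],\qquad Y'=(Y_1,\dots,Y_{e-1}).
\]

We need to bound its degree $L$. Its discriminant is not zero, so it has $L$ distinct roots when $Y'=b$, for some $b\in\OO^{e-1}$. The section $V_b=V\cap\{Y'=b\}$ then meets $Z_f$ in a finite set with at least $L$ elements. The degrees of the components of $V_b$ add up to at most $\delta$. These components have dimension at least one, and those which meet $\OO^s$ are curves, because the projection is finite. Each such curve has infinitely many points in $\OO^s$ but only finitely many in $Z_f$. Theorem \ref{theo:bezout} now gives
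\[
L\le\delta(2\delta)^{O(1)} .
\]

Put $R=L\delta^{s-e}$. Dividing by $\omega_s,\dots,\omega_e$ in turn, we can write any monomial in the original variables as
\begin{equation}\label{eq:expand}
X^\alpha=\sum_{\beta}\sum_\nu b_{\alpha\beta\nu}\,Y^\beta(Y')^\nu\qquad\text{on }\mathcal S\cap V .
\end{equation}
Here $b_{\alpha\beta\nu}\in\OO$, and $Y^\beta$ runs over a fixed set of at most $R$ monomials in $Y_e,\dots,Y_s$. All the coordinates $Y_j$ have absolute value at most $1/p$ on $\mathcal S$.

Choose $e$ of the original variables which are algebraically independent on $V$, and put
\[
H=\lfloor2e\lg(2pN)\rfloor+1,\qquad B=2RH^{e-1},\qquad\mu=B^e .
\]
Consider the $\mu$ monomials $X^\alpha$ in these variables with all exponents less than $B$, and let $\Delta$ be the determinant of their values at any $\mu$ points of $\mathcal S\cap V$. It is a rational integer, and its ordinary absolute value is at most
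\begin{equation}\label{eq:size}
\mu!\,(pN)^{eB\mu}\le(2pN)^{eB\mu}<p^{BH\mu/2}.
\end{equation}
On the other hand, substitute (\ref{eq:expand}) and expand by multilinearity. Only terms with $\mu$ distinct pairs $(\beta,\nu)$ survive. At most $R(BH)^{e-1}=\mu/2$ pairs have total degree $|\nu|<BH$, so every surviving term is divisible by $p^{BH\mu/2}$. (If $e=1$ no term survives.) By (\ref{eq:size}), $\Delta=0$.

The $\mu$ monomials are therefore linearly dependent on $\mathcal S\cap V$, while they are independent on $V$. A relation among them is a polynomial of degree less than $eB$, as required in (ii).
\end{proof}

\section{The $L$-functions at the central point}

We return to $\pi$ and $K$ as in Section \ref{sec:background}, and fix a non-zero ideal $\cc$ of $K$. All constants in this section depend only on $\pi$, $K$ and $\cc$.

\begin{theorem}\label{theo:powers}
Let $\chi$ and $\xi$ be anticyclotomic characters of conductor dividing $\cc$, and suppose that the infinity type of $\xi$ is nondegenerate. Then the number of $n\in\Z$ for which $\chi\xi^n$ is admissible and
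\[
L(1/2,\pi_K\otimes\chi\xi^n)=0
\]
is bounded in terms of $\pi$, $K$ and $\cc$ alone.
\end{theorem}

If no component of the infinity type of $\xi$ is zero, then $\chi\xi^n$ is admissible for all large $|n|$. In that case all but finitely many of the central values are non-zero.

\begin{theorem}\label{theo:box}
There is a constant $\kappa$ with the following property. For $N\ge3$, the number of admissible $\chi$ of conductor dividing $\cc$, with all $|m_\sigma|\le N$ and with $L(1/2,\pi_K\otimes\chi)=0$, is
\[
\ll N^{r(K)}(\log N)^\kappa .
\]
In particular, it is $\ll(\log N)^\kappa$ if $K$ is generic.
\end{theorem}

\subsection{The $p$-adic $L$-functions}

Fix a prime $p\ge5$ which splits completely in $K$ and is prime to $\cc$, to the level of $\pi$ and to the order of $(\OO_K/\cc)^\times$. By a theorem of Dimitrov \cite[Proposition 0.1]{Di}, if $p$ is large then the image of the residual Galois representation of $\pi$ contains a conjugate of $\mathrm{SL}_2(\mathbb F_p)$. We assume that this is so. As this group is perfect, the representation remains absolutely irreducible over $K$.

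Let $\Gamma\cong\Z_p^d$ be the Galois group of the anticyclotomic $\Z_p^d$-extension of $K$, regarded as a quotient of the idele class group. We fix a basis of $\Gamma$. The continuous $\C_p^\times$-valued characters of $\Gamma$ are then the points of $\G^d(\C_p)$, and the $\OO$-valued measures on $\Gamma$ are the elements of $\OO[[T_1,\dots,T_d]]$. Given an isomorphism $\iota:\C\to\C_p$, the \emph{avatar} of an anticyclotomic character $\phi$ of infinity type $m$ is
\[
\phi^\iota(a)=\iota\big(\phi(a)a_\infty^{-m}\big)\,a_p^m .
\]
Here $a_p\mapsto a_p^m$ is the continuous extension of $\alpha\mapsto\iota(\alpha^m)$ to $(K\otimes\Q_p)^\times$. Conversely, a character of $\Gamma$ which agrees with $a_p^m$ near $a_p=1$ is the avatar of an anticyclotomic character of infinity type $m$, unramified outside $p$.

\begin{lemma}[Hsieh {\cite[Theorems A and B]{Hs}}]\label{lem:hsieh}
Let $\Sigma$ be a CM type of $K$, and let $\lambda$ be an anticyclotomic character whose infinity type is $k_\sigma/2$ at each $\sigma\in\Sigma$. For every $\iota$ there is a series $\mathcal P\in\OO[[T_1,\dots,T_d]]$ such that
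\[
\mathcal P(\phi^\iota)=0\iff L(1/2,\pi_K\otimes\lambda\phi)=0
\]
whenever $\phi^\iota$ is a character of $\Gamma$ and the infinity type of $\phi$ is non-negative on $\Sigma$. If $\lambda$ has order prime to $p$ on the local units at every prime of $K$ that is not split over $F$, then $\mathcal P\ne0$.
\end{lemma}

Hsieh's conditions on the non-split part of the level are empty under our Heegner hypothesis. Every CM type is $p$-ordinary for every $\iota$, and $p$ is unramified in $F$, because $p$ splits completely. His formula expresses $\mathcal P(\phi^\iota)^2$ as the central value times periods, gamma factors, epsilon factors, non-zero constants and values of characters, and the inverse squares of Euler factors above $p$ evaluated at $1/2$. These last are non-zero, as the Satake parameters of $\pi$ above $p$ are less than $p^{1/2}$ in absolute value. This gives the equivalence in the lemma.

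We next parametrise the family. Let $h_K$ be the class number of $K$ and $w_K$ its number of roots of unity. For $m\in h_Kw_K\XX$, and an idele $a$ whose ideal has $h_K$th power $(\alpha)$, put
\[
\xi_m(a)=a_\infty^m\,\alpha^{-m/h_K}.
\]
If $\alpha/\bar\alpha$ is a unit then it is a root of unity, and $\alpha^{m/h_K}=1$. So $\xi_m$ is well defined. It is an unramified anticyclotomic character of infinity type $m$, and $\xi_{m+m'}=\xi_m\xi_{m'}$. Its avatar is $a\mapsto\iota(\alpha^{-m/h_K})a_p^m$, which has values in $\Z_p^\times$. For $m$ in the lattice
\[
\XX'=e\XX,\qquad e=(p-1)h_Kw_K,
\]
the values lie in $1+p\Z_p$, and the avatar is a character of $\Gamma$.

From now on we fix $\iota$, and write $\gamma(m)=\xi_m^\iota\in(1+p\Z_p)^d$ for $m\in\XX'$. The formula for the avatar shows that
\begin{equation}\label{eq:change}
\xi_m^{\iota\tau}=\gamma(\tau m)\qquad\text{for all }\tau\in\operatorname{Aut}(\C).
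\end{equation}
Identify $K\otimes\Q_p$ with $\prod_\sigma\Q_p$ by means of $\iota$. On a unit $(a_\sigma)$ of this algebra, the logarithm of $\xi_m^\iota$ is $\sum_\sigma m_\sigma\log_pa_\sigma$. Hence the linear map
\begin{equation}\label{eq:iso}
\log_p\gamma:\XX'\otimes\Q_p\longrightarrow\Q_p^d
\end{equation}
is injective, and so it is an isomorphism.

The $\xi_m$ with $m\in\XX'$ form a subgroup of finite index in the group of anticyclotomic characters of conductor dividing $\cc$. An admissible character also determines a CM type $\Sigma$, namely the set of $\sigma$ at which its infinity type is positive. The admissible characters therefore fall into finitely many \emph{classes}
\[
\{\chi_0\xi_m:m\in\mathcal C\},\qquad \mathcal C=\{m\in\XX':m_{0,\sigma}+m_\sigma\ge k_\sigma/2\text{ for all }\sigma\in\Sigma\},
\]
where $\chi_0$ is a member of the class and $m_0$ is its infinity type. It is enough to prove both theorems within one class, which we now fix. Note that $\mathcal C$ is the set of lattice points in a convex region.

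Let $\mathcal T\subset\operatorname{Aut}(\C)$ be a finite set, containing $1$, which represents the Galois group of the normal closure of $K$. A subgroup $H\subset\mu_{p^\infty}^d$ can be regarded as a group of Hecke characters of finite order by means of any $\iota\tau$. The resulting group does not depend on $\tau$, because $\tau$ only permutes the generators of each cyclic subgroup.

\begin{lemma}\label{lem:ideals}
There are ideals $I_\tau\subset\Lambda_d$, for $\tau\in\mathcal T$, such that for all $m\in\mathcal C$ and all subgroups $H\subset\mu_{p^\infty}^d$,
\[
L(1/2,\pi_K\otimes\chi_0\xi_m\varepsilon)=0\text{ for all }\varepsilon\in H\iff I_\tau\text{ vanishes on }\gamma(\tau m)H .
\]
These conditions never hold for $H=\mu_{p^\infty}^d$.
\end{lemma}

\begin{proof}
Define $m'\in\XX$ by $m'_\sigma=m_{0,\sigma}-k_\sigma/2$ for $\sigma\in\Sigma$. The group $\G^d(\C_p)$ is divisible, so it contains an $e$th root of $\xi_{em'}^{\iota\tau}$. This root is the avatar $\phi^{\iota\tau}$ of an anticyclotomic character $\phi$ of infinity type $m'$, unramified outside $p$. Apply Lemma \ref{lem:hsieh} to $\iota\tau$ and $\lambda=\chi_0\phi^{-1}$. The resulting series $\mathcal P$ is non-zero, by the choice of $p$. Put $\mathcal P_\tau(z)=\mathcal P(\phi^{\iota\tau}z)$. By (\ref{eq:change}), the condition on the left in the lemma says that $\mathcal P_\tau$ vanishes on $\gamma(\tau m)H$.

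Let $\nu$ be the measure corresponding to $\mathcal P_\tau$, and suppose that $H$ is finite. By orthogonality of characters, the last condition says that the integral of the function $\gamma(\tau m)$ against $\nu$ is zero over every coset of $H^\perp\subset\Gamma$. If this held for all finite $H$ we would have $\nu=0$. This proves the final assertion.

Let $I_\tau$ be generated by the series $\vartheta(\mathcal P_\tau)$, where $\vartheta$ runs over the $\Q_p$-linear maps $\C_p\to\Q_p$ with $\vartheta(\OO)\subset\Z_p$, applied to the coefficients. These maps are continuous, and they separate points because $\C_p$ is a Banach space over $\Q_p$. The function $\gamma(\tau m)$ has values in $\Q_p$, so $\vartheta$ commutes with the integrals above. Hence $\mathcal P_\tau$ vanishes on $\gamma(\tau m)H$ if and only if $I_\tau$ does. An infinite $H$ is the union of its finite subgroups, so the lemma follows.
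\end{proof}

\subsection{Changing the isomorphism}

Let $M\ge1$ be an integer which is at least the bound of Theorem \ref{theo:bezout} for $D=1$ and for each of the ideals $I_\tau$. We call $m\in\mathcal C$ a \emph{zero} if $L(1/2,\pi_K\otimes\chi_0\xi_m)=0$.

\begin{lemma}\label{lem:grid}
Let $m_1\in\XX'$, and let $v_1,\dots,v_t\in\XX'$ be non-zero. Suppose that every point of
\[
\mathcal B=\{m_1+j_1v_1+\dots+j_tv_t:\ j_i\in\Z,\ 0\le j_i\le M\}
\]
lies in $\mathcal C$ and is a zero. Then the vectors $\tau v_i$, for $\tau\in\mathcal T$ and $1\le i\le t$, do not span $\XX\otimes\Q$.
\end{lemma}

\begin{proof}
Call a subgroup $H\subset\mu_{p^\infty}^d$ \emph{null} if the conditions of Lemma \ref{lem:ideals} hold for every $m\in\mathcal B$. The trivial group is null. Fix $\tau$ and $i$, write $\gamma(\tau v_i)=\exp(pA)$ with $A\in\Z_p^d$, and let $H_{\tau,i}$ be the torsion subgroup of $S_{\Q_pA}$. We claim that if $H$ is null then so is $HH_{\tau,i}$.

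Let $m\in\mathcal B$ and $\varepsilon\in H$, and put $z_0=\gamma(\tau m)\varepsilon$. There are at least $M+1$ integers $j$ with $m+jv_i\in\mathcal B$, and for each of them $I_\tau$ vanishes at $z_0\exp(pAj)$. By Theorem \ref{theo:bezout} with $s=1$, the ideal $I_\tau$ vanishes on $z_0S_{\Q_pA}$. Here it is essential that the bound in that theorem does not depend on $z_0$. As $\varepsilon$ was arbitrary, $I_\tau$ vanishes on $\gamma(\tau m)HH_{\tau,i}$. This proves the claim.

It follows that the product of all the $H_{\tau,i}$ is null. If the $\tau v_i$ spanned $\XX\otimes\Q$, then the lines $\Q_pA$ would span $\Q_p^d$, because (\ref{eq:iso}) is an isomorphism. The product would then be all of $\mu_{p^\infty}^d$, contrary to Lemma \ref{lem:ideals}.
\end{proof}

\subsection{Counting the zeros}

\begin{proof}[Proof of Theorem \ref{theo:powers}]
The least positive power of $\xi$ which lies in $\{\xi_m:m\in\XX'\}$ is $\xi_v$, where $v$ is nondegenerate. The characters $\chi\xi^n$ in our class, if there are any, are the $\chi_0\xi_{m_1+jv}$, for some $m_1$ and for $j$ in an interval of integers. Suppose that more than $M$ of them have vanishing central value. By Lemma \ref{lem:ideals} and Theorem \ref{theo:bezout}, the ideal $I_1$ vanishes at $\gamma(m_1+jv)$ for all $j$. So every $j$ in the interval gives a zero, and there are $M+1$ consecutive ones. This contradicts Lemma \ref{lem:grid}. Hence each class contributes at most $M$ values of $n$.
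\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:box}]
Write $r=r(K)$, and apply Theorem \ref{theo:count} to $I_1$ and $\gamma$. By Lemma \ref{lem:ideals}, the zeros of size $O(N)$ lie on $O((\log N)^\kappa)$ affine subspaces $E$, and every point of $E\cap\mathcal C$ is a zero. It is enough to show that each $E\cap\mathcal C$ has $O(N^r)$ points of size $O(N)$.

Put $M'=(r+1)M$. Suppose that $E\cap\mathcal C$ contains affinely independent points $m_1,\dots,m_{r+2}$ which are congruent modulo $M'\XX'$. The vectors
\[
v_i=(m_{i+1}-m_1)/M'\qquad(1\le i\le r+1)
\]
lie in $\XX'$. The set $\mathcal B$ of Lemma \ref{lem:grid} is contained in the convex hull of the $m_i$, and hence in $E\cap\mathcal C$. By that lemma, the $\tau v_i$ span a proper stable subspace of $\XX\otimes\Q$. Its dimension is at least $r+1$, which contradicts the definition of $r$.

So the points of $E\cap\mathcal C$ in each of the $(M')^d$ residue classes lie on an affine subspace of dimension at most $r$. Such a subspace projects injectively to some set of at most $r$ coordinates, and so it has $O(N^r)$ lattice points of size $O(N)$.
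\end{proof}

Here is a concrete case.

\begin{corollary}
Let $\mathcal E/\Q$ be an elliptic curve without complex multiplication. Let $l\ge5$ be a prime such that every prime of bad reduction of $\mathcal E$ is $1$ modulo $l$, and let $K=\Q(\zeta_l)$.
\begin{enumerate}
\item[(a)] Let $\xi$ be an anticyclotomic character whose infinity type takes the same non-zero value at the embeddings $\zeta_l\mapsto e^{2\pi ia/l}$ with $0<a<l/2$. Then $L(1/2,\mathcal E_K\otimes\xi^n)\ne0$ for all but finitely many $n$.
\item[(b)] Let $l=5$, and consider the unramified anticyclotomic characters $\chi$ with $1\le|m_\sigma|\le N$ for all $\sigma$. Their number is of order $N^2$, and $L(1/2,\mathcal E_K\otimes\chi)=0$ for $O((\log N)^\kappa)$ of them.
\end{enumerate}
\end{corollary}

To see this, take $\pi$ to be the base change of the newform of $\mathcal E$ to the real subfield of $K$. The CM type in (a) is nondegenerate by Kubota \cite{Ku}, and in (b) we have $r(K)=0$ because $K$ is a cyclic quartic field. The curves of conductor $11$ are examples with $l=5$.

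\section{Conclusion}

We have shown that Greenberg's finiteness theorem has a counterpart for Hilbert modular forms over CM fields of any degree, along every nondegenerate direction. For a generic CM field, the whole $d$-dimensional family has at most a power of $\log N$ central zeros. Of the $L$-functions we have used only that they can be interpolated, for each isomorphism $\C\cong\C_p$, by a non-zero Iwasawa function. Several questions remain open. (1) Is the number of zeros in Theorem \ref{theo:box} bounded when $r(K)=0$? (2) Does Theorem \ref{theo:powers} hold for degenerate infinity types, such as those which come from an imaginary quadratic subfield of $K$? Changing the isomorphism then produces only some of the twists. (3) Can the constants be made effective? Ours depend on the Noetherian property used in Lemma \ref{lem:monsky}. (4) Is there a similar result for central derivatives when the sign is $-1$?

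\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, On Schanuel's conjectures, \emph{Ann. of Math.} \textbf{93} (1971), 252--268.

\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, On the structure of non-Archimedean analytic curves, in \emph{Tropical and non-Archimedean geometry}, Contemp. Math. \textbf{605}, Amer. Math. Soc., 2013, 93--121; arXiv:1404.0279.

\bibitem{Be} V. G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{BDP} M. Bertolini, H. Darmon and K. Prasanna, Generalized Heegner cycles and $p$-adic Rankin $L$-series, \emph{Duke Math. J.} \textbf{162} (2013), 1033--1148.

\bibitem{BCN} G. Binyamini, R. Cluckers and D. Novikov, Point counting and Wilkie's conjecture for non-Archimedean Pfaffian and Noetherian functions, \emph{Duke Math. J.} \textbf{171} (2022); arXiv:2009.05480.

\bibitem{BK} G. Binyamini and F. Kato, Rational points of rigid-analytic sets: a Pila--Wilkie type theorem, arXiv:2203.10530.

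\bibitem{BN} G. Binyamini and D. Novikov, Wilkie's conjecture for restricted elementary functions, \emph{Ann. of Math.} \textbf{186} (2017), 237--275.

\bibitem{BNZ} G. Binyamini, D. Novikov and B. Zak, Wilkie's conjecture for Pfaffian structures, \emph{Ann. of Math.} \textbf{199} (2024), 795--821.

\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} \textbf{59} (1989), 337--357.

\bibitem{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem{BHTY} A. Burungale, W. He, Y. Tian and X. Ye, Mod $\ell$ non-vanishing of self-dual Hecke $L$-values over CM fields and applications, arXiv:2508.19706.

\bibitem{CCL} R. Cluckers, G. Comte and F. Loeser, Non-Archimedean Yomdin--Gromov parametrizations and points of bounded height, \emph{Forum Math. Pi} \textbf{3} (2015), e5.

\bibitem{CV} C. Cornut and V. Vatsal, Nontriviality of Rankin--Selberg $L$-functions and CM points, in \emph{$L$-functions and Galois representations}, London Math. Soc. Lecture Note Ser. \textbf{320}, 2007, 121--186.

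\bibitem{Di} M. Dimitrov, Galois representations modulo $p$ and cohomology of Hilbert modular varieties, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{38} (2005), 505--551.

\bibitem{Gr83} R. Greenberg, On the Birch and Swinnerton-Dyer conjecture, \emph{Invent. Math.} \textbf{72} (1983), 241--265.

\bibitem{Gr85} R. Greenberg, On the critical values of Hecke $L$-functions for imaginary quadratic fields, \emph{Invent. Math.} \textbf{79} (1985), 79--94.

\bibitem{HB} D. R. Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} \textbf{155} (2002), 553--598.

\bibitem{Hi} H. Hida, The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions, \emph{Ann. of Math.} \textbf{172} (2010), 41--137.

\bibitem{Hs} M.-L. Hsieh, Special values of anticyclotomic Rankin--Selberg $L$-functions, \emph{Doc. Math.} \textbf{19} (2014), 709--767; arXiv:1112.1580.

\bibitem{Ku} T. Kubota, On the field extension by complex multiplication, \emph{Trans. Amer. Math. Soc.} \textbf{118} (1965), 113--122.

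\bibitem{Mo} P. Monsky, On $p$-adic power series, \emph{Math. Ann.} \textbf{255} (1981), 217--227.

\bibitem{PW} J. Pila and A. J. Wilkie, The rational points of a definable set, \emph{Duke Math. J.} \textbf{133} (2006), 591--616.

\bibitem{Se} V. Serban, An infinitesimal $p$-adic multiplicative Manin--Mumford conjecture, \emph{J. Th\'eor. Nombres Bordeaux} \textbf{30} (2018), 393--408.

\end{thebibliography}

\end{document}
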